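\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\counterwithin*{claim}{theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\di}{\mathrm{d}_i}
\newcommand{\initial}{\mathrm{in}}

\title[Strong solutions for the continuum directed polymer]{Strong solutions and a coalescing flow for the continuum directed polymer}
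\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The continuum directed random polymer is a weak solution of an SDE whose drift is the gradient of a solution of the KPZ equation. This drift depends on time and has the spatial regularity of white noise. We prove that, for almost every environment and every starting point, the SDE has a pathwise unique strong solution, which is the limit in probability of the solutions in mollified environments. The proof uses a Zvonkin-type transformation, given here by a quotient of two solutions of the stochastic heat equation. With the same transformation we show that the solutions coalesce instantly: after a short time $t$, the image of an interval of length $L$ consists on average of about $L/t$ points. In the associated continuity equation with transport noise, smooth data become purely atomic.
\end{abstract}

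\maketitle

\section{Introduction}

Let $\xi$ be a space-time white noise on $\R^2$, defined on a probability space $(\Xi,\mathscr{G},\bP)$. Let $W$ be a one-dimensional Brownian motion on a second stochastic basis $(\Omega,\F,(\F_t)_t,\P)$, which satisfies the usual conditions. Fix times $0<T<T_*$ and a nonzero, nonnegative measure $\nu$ on $\R$ such that
\begin{equation}\label{eq:H}\tag{H}
\int_\R e^{-a|y|}\,\nu(dy)<\infty\qquad\text{for some } a>0.
\end{equation}
Let $Z$ be the solution of the backward stochastic heat equation
\begin{equation}\label{eq:she}
-\partial_t Z=\tfrac12\partial_x^2Z+Z\xi,\qquad Z_{T_*}=\nu .
\end{equation}
Up to a reversal of time, $\log Z$ is the Cole--Hopf solution of the KPZ equation, and $b=\partial_x\log Z$ solves the stochastic Burgers equation. Hypothesis \eqref{eq:H} covers narrow wedge data, flat data and, after conditioning, Brownian data. Our subject is the SDE
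\begin{equation}\label{eq:sde}
dX_t=b_t(X_t)\,dt+dW_t\quad\text{for } t\in[s,T],\qquad X_s=x .
\end{equation}
The drift is a distribution, of spatial H\"older regularity just below $-1/2$. The equation is known to be well-posed in the weak sense, and the law of its solution is the continuum directed random polymer. We ask whether the polymer is a function of $\xi$ and $W$, and if so, what kind of flow it generates. The answer also describes the stochastic continuity and transport equations
\begin{equation}\label{eq:spde}
d\mu+\partial_x(b\mu)\,dt+\partial_x\mu\circ dW_t=0,\qquad
du+b\,\partial_xu\,dt+\partial_xu\circ dW_t=0 .
\end{equation}

\subsection{Main results}
A solution of \eqref{eq:sde} is a process $X$ which has the transition probabilities of the polymer and for which $X-W$ has zero quadratic variation (Definition~\ref{def:solution}). We also consider the usual regularization. Let $Z^\eps$ solve \eqref{eq:she} with $\xi$ replaced by its spatial mollification $\xi^\eps$. Then $b^\eps=\partial_x\log Z^\eps$ is smooth in space, and we let $X^\eps$ be the maximal classical solution of
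\begin{equation}\label{eq:sde_eps}
dX^\eps_t=b^\eps_t(X^\eps_t)\,dt+dW_t,\qquad X^\eps_s=x,
\end{equation}
with the convention that $X^\eps=+\infty$ after any explosion.

\begin{theorem}\label{thm:strong}
Assume \eqref{eq:H}. There is an event $\Xi_0$ with $\bP(\Xi_0)=1$ such that the following holds for all $s\in[0,T)$ and $x\in\R$.
\begin{enumerate}[label=(\roman*)]
\item For every environment in $\Xi_0$, and on every stochastic basis with a Brownian motion $W$, the SDE \eqref{eq:sde} has a solution $X=X^{s,x}$, unique up to indistinguishability. The processes $X$ and $(W_t-W_s)_{t\ge s}$ generate the same augmented filtration.
\item As $\eps\to0$, we have $\sup_{t\in[s,T]}|X^\eps_t-X_t|\to0$ in $\bP\otimes\P$-probability.
\end{enumerate}
\end{theorem}

The proof is given in Sec.~\ref{sec:proof_strong}. Since $T<T_*$ is arbitrary, the solution is determined on all of $[s,T_*)$. Distinct trajectories of \eqref{eq:sde_eps} never meet. The next theorem shows that the limit behaves in the opposite way.

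\begin{theorem}\label{thm:flow}
Assume \eqref{eq:H}, fix an environment in $\Xi_0$, and let $0\le s<t\le T$.
\begin{enumerate}[label=(\roman*)]
\item The field $(X^{s,x}_t)_{x\in\R}$ has a nondecreasing right-continuous modification $X_{s,t}$. For all $s'\in(s,t)$ and $x\in\R$, we have $X_{s,t}(x)=X_{s',t}(X_{s,s'}(x))$ $\P$-a.s.
\item For every $R>0$,
\begin{equation}\label{eq:rate}
\lim_{v\downarrow0}\ \sup_{-R\le x<x'\le R}\ \frac{v}{x'-x}\,
\Bigl|\P\bigl(X_{s,s+v}(x)=X_{s,s+v}(x')\bigr)-e^{-(x'-x)/v}\Bigr|=0 .
\end{equation}
\item The map $X_{s,t}$ is $\P$-a.s.\ a step function. The number $\mathcal N_{s,t}(x,x')$ of its jumps in $(x,x']$ has finite expectation, and
\[
\lim_{v\downarrow0}\, v\,\E\bigl[\mathcal N_{s,s+v}(x,x')\bigr]=x'-x .
\]
\end{enumerate}
\end{theorem}

This is proved in Sec.~\ref{sec:coalescence}. To state the consequence for \eqref{eq:spde}, let $\mu_\initial$ be a finite signed measure with compact support, and put $u_\initial(y)=\mu_\initial((-\infty,y])$. For the drift $b^\eps$, the method of characteristics gives $\mu^\eps_t=(X^\eps_{0,t})_\#\mu_\initial$ and $u^\eps_t(y)=\mu^\eps_t((-\infty,y])$, where $X^\eps_{0,t}$ is the local flow of \eqref{eq:sde_eps}.

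\begin{corollary}\label{cor:spde}
For $t\in(0,T]$, set $\mu_t=(X_{0,t})_\#\mu_\initial$ and $u_t(y)=\mu_t((-\infty,y])$. Then $\int\vartheta\,d\mu^\eps_t\to\int\vartheta\,d\mu_t$ and $u^\eps_t(y)\to u_t(y)$ in $\bP\otimes\P$-probability, for all $\vartheta\in C_c(\R)$ and $y\in\R$. Almost surely, $\mu_t$ is a finite sum of atoms and $u_t$ is a step function.
\end{corollary}

\subsection{Background and approach}

The continuum directed polymer was constructed by T.~Alberts, K.~Khanin and J.~Quastel \cite{AKQ}, who showed that its law is singular with respect to Wiener measure. F.~Delarue and R.~Diel \cite{DD} gave a meaning to \eqref{eq:sde} by rough path methods. They proved weak existence and uniqueness for a class of time-dependent drifts of regularity above $-2/3$, and applied this to M.~Hairer's solution \cite{Hairer} of the periodic KPZ equation. The real line was treated by N.~Perkowski and T.~C.~Rosati \cite{PR}; see also \cite{KP} for weak solution concepts in this regime. These results concern the law of the solution. To our knowledge, strong existence and pathwise uniqueness have remained open.

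The known strong theory stops short of \eqref{eq:sde}. In one dimension, pathwise uniqueness holds for drifts of regularity strictly above $-1/2$. This is due to R.~F.~Bass and Z.-Q.~Chen \cite{BC} in the autonomous case, and to P.-\'E.~Chaudru de Raynal and S.~Menozzi \cite{CM} in the time-dependent case. The result closest to Theorem~\ref{thm:strong} is that of Y.~Hu, K.~L\^e and L.~Mytnik \cite{HLM} on the Brox diffusion. There the drift is a white noise which does not depend on time, so that an explicit scale function is available. In higher dimensions, E.~Hess-Childs and K.~Rowan \cite{HR} have shown that pathwise uniqueness can fail at any negative regularity. Coalescence is known for other rough one-dimensional equations, for example \cite{BBKM,Harris}, but we know of no earlier version of Theorem~\ref{thm:flow}.

Our starting point is the scheme used by M.~C.~{\O}rke \cite{Orke} for drifts in $L^q_tC^{0,\alpha}_x$, which goes back to A.~K.~Zvonkin \cite{Zvonkin} and to F.~Flandoli, M.~Gubinelli and E.~Priola \cite{FGP}. One solves
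\begin{equation}\label{eq:kolmogorov}
\partial_tg+b\,\partial_xg+\tfrac12\partial_x^2g=0,\qquad g_\tau(x)=x,
\end{equation}
or a damped version of it, makes $\partial_xg$ close to $1$, and studies $g_t(X_t)$ in place of $X_t$. We take two points from \cite{Orke}. The Duhamel formula gives the regularity of $g$ without any loss in the exponent, and the modulus of continuity of $\partial_xg$ only has to be square integrable in time.

For the Burgers drift, the product $b\,\partial_xg$ is not classically defined. However, $g$ is a quotient $V/Z$ of two solutions of the stochastic heat equation, so $Z^2\partial_xg$ is their Wronskian. Such determinants were studied by N.~O'Connell and J.~Warren \cite{OW}. C.~H.~Lun and J.~Warren \cite{LW} proved their continuity by means of a Duhamel formula with the kernel of Dyson's Brownian motion. We follow their idea, and prove in full the two-particle estimate that we need. It shows that $\partial_xg$ has H\"older exponent exactly $1/2$ in $L^p(\bP)$.

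This is the borderline case of the argument of T.~Yamada and S.~Watanabe \cite{YW}. Kolmogorov's criterion only gives pathwise exponents below $1/2$, and by M.~T.~Barlow's examples \cite{Barlow} these do not suffice. We use instead a pointwise modulus $\sqrt{r\log(1/r)}$ whose constant is square integrable along the polymer. Weights of this kind appear in the work of N.~Champagnat and P.-E.~Jabin \cite{CJ}.

For Theorem~\ref{thm:flow} we compute the spatial quadratic variation of $\partial_xg$. An averaging argument then shows that the distance between two nearby solutions behaves like Feller's branching diffusion $d\Delta=\sqrt{2\Delta}\,dB$. The exponential in \eqref{eq:rate} is the extinction probability of this diffusion.

\subsection{Outline}
Sec.~\ref{sec:prelim} recalls facts about \eqref{eq:she} and defines solutions of \eqref{eq:sde}. Sec.~\ref{sec:pde} treats equation \eqref{eq:kolmogorov} and involves only the environment. Theorems~\ref{thm:strong} and~\ref{thm:flow} are proved in Secs.~\ref{sec:sde} and~\ref{sec:coalescence}, and Corollary~\ref{cor:spde} in Sec.~\ref{sec:spde}.

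\subsection{Notation}
We write $K_v(x)=(2\pi v)^{-1/2}e^{-x^2/2v}$ for the heat kernel and $\norm{\cdot}_p$ for the norm of $L^p(\bP)$, where $p\in[2,\infty)$. The symbol $\E$ is the expectation under $\P$, with the environment fixed. The parabolic distance between $(t,x)$ and $(t',x')$ is $\mathsf d=|t-t'|^{1/2}+|x-x'|$. We put $\D_n=\{k2^{-n}T:1\le k\le2^n\}$ and $\D=\bigcup_n\D_n$, and for $\tau\in\D_n$ we let $I_{n,\tau}=[\tau-2^{-n}T,\tau]$. Finally,
\[
\omega(r)=r\log(e+1/r),\qquad\omega(0)=0 .
\]
This function is increasing and subadditive, and $\int_0^1dr/\omega(r)=\infty$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The stochastic heat equation}

For $\eps\in(0,1]$, let $\xi^\eps$ be the spatial convolution of $\xi$ with an even standard mollifier $\rho^\eps$, and let $Q^\eps=\rho^\eps*\rho^\eps$. We set $\xi^0=\xi$. Integrals against $\xi^\eps$ are backward It\^o--Walsh integrals, so the integrand at time $u$ depends on the noise after time $u$. The inequalities of Burkholder--Davis--Gundy (BDG), Minkowski and Young give
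\begin{equation}\label{eq:bdg}
\Bigl\|\iint F_u(y)\,\xi^\eps(du,dy)\Bigr\|_p^2\le C_p\iint\norm{F_u(y)}_p^2\,dy\,du,\qquad\eps\in[0,1].
\end{equation}
A mild solution $U$ of the backward equation with noise $\xi^\eps$ satisfies, for $t<t'$,
\begin{equation}\label{eq:mild}
U_t(x)=K_{t'-t}*U_{t'}(x)+\int_t^{t'}\!\!\int_\R K_{u-t}(x-y)U_u(y)\,\xi^\eps(du,dy).
\end{equation}
We use the following regular version of the Green's function.

\begin{theorem}[Alberts, Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{AJRS}]\label{thm:green}
The Green's function of \eqref{eq:she} has a version $\cZ(s,x;t,y)=K_{t-s}(y-x)\tilde\cZ(s,x;t,y)$ with the following properties, $\bP$-a.s.
\begin{enumerate}[label=(\roman*)]
\item The function $\tilde\cZ$ is continuous and strictly positive for $0\le s\le t\le T_*$ and $x,y\in\R$. It equals $1$ when $s=t$, and it grows at most polynomially in $(x,y)$, uniformly in $s$ and $t$.
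\item For all $s<u<t$ and $x,y\in\R$, $\int\cZ(s,x;u,z)\cZ(u,z;t,y)\,dz=\cZ(s,x;t,y)$.
\end{enumerate}
\end{theorem}

For $\tau\in(0,T]$, set
\[
Z_t(x)=\int\cZ(t,x;T_*,y)\,\nu(dy),\qquad V_t(x)=\int\cZ(t,x;\tau,y)\,y\,Z_\tau(y)\,dy .
\]
These are the mild solutions with data $Z_{T_*}=\nu$ and $V_\tau(x)=xZ_\tau(x)$; see \cite{AJRS}. By \eqref{eq:H} and Theorem~\ref{thm:green}, they are a.s.\ continuous on $[0,T]\times\R$ and $[0,\tau]\times\R$ respectively, $Z$ is strictly positive, and for some $c>0$ and a random constant $C$,
\begin{equation}\label{eq:growth}
Z_t(x)\le Ce^{c|x|},\qquad|V_t(x)|\le Ce^{c|x|}.
\end{equation}

Let $Z^\eps$ and $V^\eps$ be the mild solutions with noise $\xi^\eps$ and data $\nu$ and $xZ^\eps_\tau(x)$. We recall some classical properties; see \cite{BeCa,CD}. For times in $[0,T]$ and $[0,\tau]$ respectively, and uniformly in $\eps\in[0,1]$ and $\tau$,
\begin{equation}\label{eq:moments}
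\norm{Z^\eps_t(x)}_p+\norm{V^\eps_t(x)}_p\lesssim e^{c|x|},\qquad
\norm{Z^\eps_t(x)-Z^\eps_{t'}(x')}_p\lesssim e^{c|x|+c|x'|}\,\mathsf d^{1/2}.
\end{equation}
Moreover, $Z^\eps_t(x)\to Z_t(x)$ and $V^\eps_t(x)\to V_t(x)$ in $L^p(\bP)$. Indeed, the $n$-th chaos kernels of $Z_t(x)$ and $V_t(x)$ have $L^2$-norm at most $C^{n+1}(n!)^{-1/4}e^{c|x|}$, and the kernels for $\eps>0$ are their mollifications. Hypercontractivity then gives the first bound and the convergence. The second bound follows from \eqref{eq:bdg} and \eqref{eq:mild}, started at a time in $(T,T_*)$. For $\eps>0$, the Feynman--Kac formula shows that $Z^\eps>0$, and that $Z^\eps$ and $V^\eps$ are smooth in $x$ with jointly continuous derivatives. They then solve their equations pointwise in the It\^o sense.

\subsection{Solutions of the SDE}

The transition density of the polymer is
\begin{equation}\label{eq:Pi}
\Pi(t,x;t',y)=K_{t'-t}(y-x)\,\Lambda(t,x;t',y),\qquad
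\Lambda(t,x;t',y)=\tilde\cZ(t,x;t',y)\frac{Z_{t'}(y)}{Z_t(x)} .
\end{equation}
The factor $\Lambda$ is continuous, and it equals $1$ when $(t',y)=(t,x)$. Given $s$, let $(t_i)$ be the partition of $[s,T]$ formed by $s$ and the points of $\D_n$ after $s$, and write $\di X=X_{t_{i+1}}-X_{t_i}$. For two arrays of random variables, $a_i\approx a_i'$ means that $\sum_i|a_i-a_i'|^2\to0$ in $\P$-probability as $n\to\infty$.

\begin{definition}\label{def:solution}
Fix the environment. A solution of \eqref{eq:sde} is a continuous adapted process $(X_t)_{t\in[s,T]}$ with $X_s=x$ such that
\begin{enumerate}[label=(\roman*)]
\item $\E[f(X_{t'})\mid\F_t]=\int\Pi(t,X_t;t',y)f(y)\,dy$ for $s\le t<t'\le T$ and bounded Borel functions $f$;
\item $\di X\approx\di W$.
\end{enumerate}
\end{definition}

Condition (i) expresses the martingale problem for $\frac12\partial_x^2+b\,\partial_x$. Condition (ii) says that $X$ is a Dirichlet process with martingale part $W$, which is the structure found in \cite{DD}. The map $(t,x)\mapsto\int\Pi(t,x;t+v,y)f(y)\,dy$ is continuous for bounded continuous $f$. Hence (i) extends to stopping times, and it is preserved by the usual augmentation of a filtration.

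\section{The Kolmogorov equation with Burgers drift}\label{sec:pde}

For $\tau\in(0,T]$ and $t\le\tau$, define $g_t=g^\tau_t=V_t/Z_t$ and $g^\eps_t=V^\eps_t/Z^\eps_t$. For $t<\tau$ we have
\begin{equation}\label{eq:g_mean}
g_t(x)=\int\Pi(t,x;\tau,y)\,y\,dy .
\end{equation}
When $\eps>0$, the noise and the It\^o corrections cancel in the quotient. Thus $g^\eps$ is a classical solution of \eqref{eq:kolmogorov} with drift $b^\eps$.

\subsection{A two-particle equation}

For $x=(x_1,x_2)$ with $x_1\ne x_2$, put
\[
D^\eps_t(x)=Z^\eps_t(x_1)V^\eps_t(x_2)-Z^\eps_t(x_2)V^\eps_t(x_1)
\]
and
\begin{equation}\label{eq:M}
M^\eps_t(x)=\frac{D^\eps_t(x)}{x_2-x_1}=Z^\eps_t(x_1)Z^\eps_t(x_2)\,\frac{g^\eps_t(x_2)-g^\eps_t(x_1)}{x_2-x_1}.
\end{equation}
We will use the following kernels on $\R^2\times\R^2$:
\begin{gather*}
k_v(x,y)=\det\bigl[K_v(x_i-y_j)\bigr]_{i,j=1}^2,\qquad q_v(x,y)=\frac{y_2-y_1}{x_2-x_1}\,k_v(x,y),\\
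H_v(x,y)=K_{2v}(x_1-y_1)K_{2v}(x_2-y_2)+K_{2v}(x_1-y_2)K_{2v}(x_2-y_1).
\end{gather*}

\begin{lemma}\label{lem:kernel}
The kernel $q_v$ extends smoothly to $x_1=x_2$, satisfies $\int q_v(x,y)\,dy=2$, and
\begin{equation}\label{eq:kernel}
|k_v|+|q_v|+\sqrt v\,|\nabla_xq_v|+v\,|\partial_vq_v|\lesssim H_v .
\end{equation}
Moreover, $\int q_v((z,z),y)\,dy_2=\bar q_v(z-y_1)$, where $\bar q_v=2K_v+vK_v''$.
\end{lemma}

\begin{proof}
The total mass is computed from the first moments of $K_v$. Set $\alpha=(x_2-x_1)/\sqrt2$ and $\beta=(y_2-y_1)/\sqrt2$. Then
\[
q_v(x,y)=K_v\Bigl(\frac{x_1+x_2-y_1-y_2}{\sqrt2}\Bigr)\,\frac\beta\alpha\bigl(K_v(\beta-\alpha)-K_v(\beta+\alpha)\bigr).
\]
By scaling, it suffices to show for $f\in\{K_1,K_1''\}$ that $\frac\beta\alpha(f(\beta-\alpha)-f(\beta+\alpha))$ and its $\alpha$-derivative are $O(K_2(\beta-\alpha)+K_2(\beta+\alpha))$. For $|\alpha|\le1$ and $|\alpha|\ge1$ respectively, this is seen by writing the expression as
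\[
-\beta\int_{-1}^1f'(\beta+\lambda\alpha)\,d\lambda
\quad\text{and}\quad
\Bigl(1+\frac{\beta-\alpha}\alpha\Bigr)f(\beta-\alpha)+\Bigl(1-\frac{\beta+\alpha}\alpha\Bigr)f(\beta+\alpha).
\]
On the diagonal, $q_v((z,z),y)=v^{-1}(y_2-y_1)^2K_v(z-y_1)K_v(z-y_2)$. Its integral in $y_2$ is $(1+(z-y_1)^2/v)K_v(z-y_1)=\bar q_v(z-y_1)$.
\end{proof}

For $v\le T$ and fixed $c$, we have $H_v(x,y)e^{c|y|}\lesssim e^{c|x|}H_{2v}(x,y)$. We also have
\begin{equation}\label{eq:Hint}
\int\Bigl(\int H_v(x,y)\,dy_2\Bigr)^2dy_1+\int H_v(x,y)Q^\eps(y_1-y_2)\,dy\lesssim v^{-1/2}.
\end{equation}

\begin{proposition}\label{prop:M}
There is $c>0$ such that for every $p$, uniformly in $\eps\in[0,1]$, $\tau\in(0,T]$ and $t,t'\in[0,\tau]$,
\begin{equation}\label{eq:M_bounds}
\norm{M^\eps_t(x)}_p\lesssim e^{c|x|},\qquad\norm{M^\eps_t(x)-M^\eps_{t'}(x')}_p\lesssim e^{c|x|+c|x'|}\,\mathsf d^{1/2}.
\end{equation}
\end{proposition}

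\begin{proof}
We drop $\eps$ from $Z$, $V$, $D$ and $M$, and allow $c$ to increase from line to line.

\begin{claim}
For $t<t'\le\tau$ and $x_1\neq x_2$,
\begin{equation}\label{eq:two}
\begin{aligned}
M_t(x)&=\frac12\int q_{t'-t}(x,y)M_{t'}(y)\,dy\\
&\quad+\int_t^{t'}\!\!\int\Bigl(\int q_{u-t}(x,y)M_u(y)\,dy_2\Bigr)\xi^\eps(du,dy_1)\\
&\quad+\frac12\int_t^{t'}\!\!\int q_{u-t}(x,y)Q^\eps(y_1-y_2)M_u(y)\,dy\,du,
\end{aligned}
\end{equation}
where the last term is absent when $\eps=0$.
\end{claim}

By \eqref{eq:mild} and the stochastic Fubini theorem, $z^i_u=K_{u-t}*Z_u(x_i)$ is a backward martingale in $u\in[t,t']$, with integrand $K_{u-t}(x_i-\cdot)Z_u$. The same holds for $w^i_u=K_{u-t}*V_u(x_i)$. Apply the product rule to $z^1w^2-z^2w^1$. This process equals $D_t(x)$ at $u=t$. Since $D$ is antisymmetric, it equals $\frac12\int k_{t'-t}D_{t'}\,dy$ at $u=t'$. The integrands of the four stochastic integrals add up to $\int k_{u-t}(x,y)D_u(y)\,dy_2$. For $\eps>0$, the difference of the two brackets has density
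\[
\int K_{u-t}(x_1-y_1)K_{u-t}(x_2-y_2)Q^\eps(y_1-y_2)D_u(y)\,dy=\frac12\int k_{u-t}\,Q^\eps D_u\,dy .
\]
For $\eps=0$, both brackets have density $\int K_{u-t}(x_1-z)K_{u-t}(x_2-z)Z_u(z)V_u(z)\,dz$, and they cancel. This proves \eqref{eq:two} with $(k,D)$ in place of $(q,M)$. Division by $x_2-x_1$ gives the claim.

\begin{claim}
The first bound in \eqref{eq:M_bounds} holds.
\end{claim}

For $\gamma>0$, let $n_\gamma(t)=\sup_xe^{-c|x|}\norm{D_t(x)}_p/(|x_2-x_1|+\gamma)$. By \eqref{eq:moments}, this is a bounded function of $t$. Since $M_\tau(x)=Z_\tau(x_1)Z_\tau(x_2)$, we have $n_\gamma(\tau)\lesssim1$ uniformly in $\gamma$. By \eqref{eq:kernel},
\[
|k_v(x,y)|\,(|y_2-y_1|+\gamma)\lesssim(|x_2-x_1|+\gamma)\,H_v(x,y).
\]
Insert this in the equation for $D$ with $t'=\tau$. Then \eqref{eq:bdg}, \eqref{eq:Hint} and the Cauchy--Schwarz inequality give
\[
n_\gamma(t)^2\lesssim1+\int_t^\tau(u-t)^{-1/2}n_\gamma(u)^2\,du,
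\]
with a constant independent of $\gamma$. A singular Gronwall inequality, such as \cite[Proposition~A.1]{Orke}, yields $n_\gamma\lesssim1$. Now let $\gamma\to0$.

\begin{claim}\label{claim:increments}
The second bound in \eqref{eq:M_bounds} holds.
\end{claim}

We may assume $\mathsf d\le1$ and vary one of $t$ and $x$ at a time. We use \eqref{eq:two} with terminal time $\tau$, and omit the factors $e^{c|x|}$.

Let $P_v(x)=\frac12\int q_v(x,y)M_\tau(y)\,dy$. The function $M_\tau$ is symmetric, and it satisfies the desired estimate by \eqref{eq:moments}. Since $\frac12q_v$ has mass one, its derivatives have mass zero. We may therefore subtract $M_\tau(x)$ under the integral, as in \cite[Lemma~3.4]{Orke}, and obtain from \eqref{eq:kernel} that
\[
\norm{P_v(x)-M_\tau(x)}_p\lesssim v^{1/4},\qquad\norm{\nabla P_v(x)}_p\lesssim v^{-1/4},\qquad\norm{\partial_vP_v(x)}_p\lesssim v^{-3/4}.
\]
The last bound controls increments in time. For increments in space, use the first bound if $v\le\mathsf d^2$ and the second otherwise. In each case the increment is $O(\mathsf d^{1/2})$.

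In the other two terms of \eqref{eq:two}, the increment of the kernel $q_v$ is bounded by $C(1\wedge\mathsf d/\sqrt v)$ times an average of kernels $H_{v'}(x'',\cdot)$ with $v'\ge v$ and $|x''-x|\le\mathsf d$. An increment in time also produces an integral over $v\in(0,\mathsf d^2)$. By \eqref{eq:bdg}, \eqref{eq:Hint} and the previous claim, the increments of these two terms are bounded in $L^p(\bP)$ by constant multiples of
\[
\Bigl(\int_0^Tv^{-1/2}\Bigl(1\wedge\frac{\mathsf d^2}v\Bigr)dv\Bigr)^{1/2}
\quad\text{and}\quad
\int_0^Tv^{-1/2}\Bigl(1\wedge\frac{\mathsf d}{\sqrt v}\Bigr)dv .
\]
Both are $O(\mathsf d^{1/2})$.
\end{proof}

By Kolmogorov's criterion, $M^\eps$ extends a.s.\ to a continuous function on $[0,\tau]\times\R^2$. Both \eqref{eq:M_bounds} and \eqref{eq:two} extend to the diagonal by continuity in $L^p(\bP)$.

\subsection{Regularity and stability}

\begin{theorem}\label{thm:pde}
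The following statements hold $\bP$-a.s., for all $R>0$.
\begin{enumerate}[label=(\roman*)]
\item For every $\tau\in\D$, the derivative $J=J^\tau=\partial_xg^\tau$ exists on $[0,\tau]\times\R$. It is locally H\"older continuous with respect to $\mathsf d$, of every order below $1/2$.
\item As $n\to\infty$, $\max_{\tau\in\D_n}\sup\{|J^\tau_t(y)-1|:t\in I_{n,\tau},\,|y|\le R\}\to0$.
\item For every $\tau\in\D$ there is a function $m=m^\tau$, which belongs to $L^4([0,\tau]\times[-R,R])$, such that
\[
|J_t(y')-J_t(y)|^2\le m_t(y)^2\,\omega(|y'-y|)\qquad\text{whenever }0<|y'-y|\le1 .
\]
\end{enumerate}
Furthermore, $g^\eps\to g$ and $\partial_xg^\eps\to J$ locally uniformly on $[0,\tau]\times\R$, in $\bP$-probability.
\end{theorem}

\begin{proof}
By \eqref{eq:M}, the derivative exists and
\begin{equation}\label{eq:J}
J_t(y)=M_t(y,y)/Z_t(y)^2 .
\end{equation}
So (i) follows from \eqref{eq:moments}, \eqref{eq:M_bounds} and the positivity of $Z$.

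Kolmogorov's criterion also gives $|M_t(y,y)-Z_\tau(y)^2|\le C_\tau(\tau-t)^{1/5}$ for $|y|\le R$, where $\sup_\tau\norm{C_\tau}_{20}<\infty$. Hence $\bP(\max_{\tau\in\D_n}C_\tau>2^{n/10})\lesssim2^{-n}$. Since $Z$ is uniformly continuous and bounded below on $[0,T]\times[-R,R]$, the Borel--Cantelli lemma proves (ii).

For (iii), it suffices to argue on the events
\begin{equation}\label{eq:event}
E_j=\bigl\{Z\ge1/j\ \text{on}\ [0,T]\times[-R-3,R+3]\bigr\},\qquad j\ge1,
\end{equation}
whose union has full probability. By \eqref{eq:J} and H\"older's inequality, we have $\norm{\one_{E_j}(J_t(y')-J_t(y))}_4\lesssim|y'-y|^{1/2}$ for $|y|,|y'|\le R+1$. Set
\[
O_l(t,y)=2^{l/2}\sup_{|y'-y|\le2^{-l}}|J_t(y')-J_t(y)|,\qquad l\ge0 .
\]
Kolmogorov's criterion, rescaled to an interval of length $2^{1-l}$, shows that $\norm{\one_{E_j}O_l(t,y)}_4$ is bounded uniformly in $l$, $t$ and $|y|\le R$. The smallest admissible $m$ satisfies $m^4\lesssim\sum_{l\ge0}(l+1)^{-2}O_l^4$. Thus $\one_{E_j}m^4$ has bounded expectation on $[0,\tau]\times[-R,R]$, and (iii) follows from Fubini's theorem.

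Finally, $Z^\eps\to Z$ and $V^\eps\to V$ pointwise in $L^p(\bP)$, and hence $M^\eps\to M$ off the diagonal. The bounds \eqref{eq:moments} and \eqref{eq:M_bounds} make the laws of $Z^\eps$ and $M^\eps$ tight for locally uniform convergence. The same holds for $V^\eps$, by the argument of Claim~\ref{claim:increments} applied to \eqref{eq:mild}. All three convergences are therefore locally uniform in probability, and the last assertion follows from \eqref{eq:J}.
\end{proof}

\subsection{Quadratic variation in space}

The next result is needed only for Theorem~\ref{thm:flow}. Write
\[
\Theta^r_t(y)=\frac{(J_t(y+r)-J_t(y))^2}{2r}.
\]

\begin{proposition}\label{prop:qv}
Almost surely, for all $\tau\in\D$, $\tau'<\tau$ and $R>0$,
\[
\lim_{r\downarrow0}\ \sup_{t\le\tau'}\ \sup_I\ \Bigl|\frac1{|I|}\int_I\bigl(\Theta^r_t(y)-J_t(y)^2\bigr)dy\Bigr|=0,
\]
where $I$ ranges over the intervals in $[-R,R]$ of length at least $r^{7/8}$.
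\end{proposition}

\begin{proof}
Let $t+r\le\tau$, $r\le1$ and $|y|\le R+2$. For a kernel $f=(f_v)_v$, put
\[
G[f](y)=\int_t^{t+r}\!\!\int\bigl(f_{u-t}(y+r-z)-f_{u-t}(y-z)\bigr)\,\xi(du,dz).
\]

\begin{claim}
In every $L^p(\bP)$,
\begin{align*}
M_t(y+r,y+r)-M_t(y,y)&=M_t(y,y)\,G[\bar q](y)+O(r^{3/4}),\\
Z_t(y+r)-Z_t(y)&=Z_t(y)\,G[K](y)+O(r^{3/4}).
\end{align*}
\end{claim}

Use \eqref{eq:two} with $t'=t+r$, and write $M=\bar M+(M-\bar M)$ on the right-hand side, where $\bar M=M_{t+r}(y,y)$. The variable $\bar M$ depends only on the noise after time $t+r$. By Lemma~\ref{lem:kernel}, its contribution to the increment is $\bar M\,G[\bar q](y)$. For $u\in[t,t+r]$, $v\le r$ and $|x''-(y,y)|\le2r$, estimate \eqref{eq:M_bounds} gives
\[
H_v(x'',z)\,\norm{M_u(z)-\bar M}_p\lesssim r^{1/4}H_{2v}(x'',z),\qquad z\in\R^2 .
\]
Hence $M-\bar M$ contributes $O(r^{1/2}r^{1/4})$ through the first term of \eqref{eq:two}, by the gradient bound in \eqref{eq:kernel}. It contributes the same order through the stochastic integral, by the last computation in the proof of Proposition~\ref{prop:M}. Since $G[\bar q]=O(r^{1/2})$, replacing $\bar M$ by $M_t(y,y)$ costs another $O(r^{3/4})$. The proof for $Z$ is the same, with \eqref{eq:mild} in place of \eqref{eq:two}.

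Let $G=G[\bar q]-2G[K]=G[(vK_v'')_v]$. The claim and \eqref{eq:J} show that, on each event \eqref{eq:event},
\begin{equation}\label{eq:linear}
J_t(y+r)-J_t(y)=J_t(y)\,G(y)+O(r^{3/4})\qquad\text{in every }L^p(\bP).
\end{equation}

\begin{claim}
If $|I|\ge r^{7/8}$, then $\bigl\||I|^{-1}\int_IG(y)^2/(2r)\,dy-1\bigr\|_p\lesssim r^{1/16}$.
\end{claim}

The process $G$ is centered, stationary and Gaussian. Its covariance $\kappa$ has Fourier transform
\[
\hat\kappa(\zeta)=4\sin^2\Bigl(\frac{r\zeta}2\Bigr)\int_0^rv^2\zeta^4e^{-v\zeta^2}\,dv
=\frac{4\sin^2(r\zeta/2)}{\zeta^2}\int_0^{r\zeta^2}w^2e^{-w}\,dw .
\]
We have $\frac1{2\pi}\int4\zeta^{-2}\sin^2(r\zeta/2)\,d\zeta=r$ and $\int_0^\infty w^2e^{-w}\,dw=2$. It follows that $\kappa(0)=2r+O(r^{3/2})$. Also $\hat\kappa\lesssim r^2\wedge\zeta^{-2}$, so $\int\kappa^2\lesssim r^3$. The variance of $|I|^{-1}\int_IG^2$ is at most $2|I|^{-1}\int\kappa^2\lesssim r^{2+1/8}$. The claim follows because all $L^p$-norms are equivalent on the second Wiener chaos.

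To conclude, it is enough to consider $I=[y,y+\lambda r^{7/8}]$ with $\lambda\in[1,2]$, since longer intervals can be partitioned into such intervals. On $I$, the function $\one_{E_j}J_t$ differs from $\one_{E_j}J_t(y)$ by $O(|I|^{1/2})$ in $L^p(\bP)$. So by \eqref{eq:linear} and the second claim, the average $F(t,r,y,\lambda)$ in the statement satisfies $\norm{\one_{E_j}F}_p\lesssim r^{1/16}$ for every $p$.

For $r\in[2^{-l-1},2^{-l}]$, choose a net of mesh $2^{-10l}$ in the four parameters, with $O(2^{40l})$ points. By Markov's inequality with large $p$ and the Borel--Cantelli lemma, a.s.\ $|F|\le2^{-l/32}$ on this net for all large $l$. By Theorem~\ref{thm:pde}(i), passing to the nearest point of the net changes the values of $J$ involved by $O(2^{-2l})$, and so changes $F$ by $O(2^{-l})$.
\end{proof}

\section{Strong solutions for the Burgers drift}\label{sec:sde}

By Theorem~\ref{thm:pde}, every sequence tending to zero has a subsequence $(\eps_k)$ such that, $\bP$-a.s.,
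\begin{equation}\label{eq:as}
g^{\eps_k}\to g\quad\text{and}\quad\partial_xg^{\eps_k}\to J\quad\text{locally uniformly, for all }\tau\in\D .
\end{equation}
Fix one such sequence. Let $\Xi_0$ be an event of full probability on which \eqref{eq:as} holds, as well as the almost sure statements of Secs.~\ref{sec:prelim} and~\ref{sec:pde} for all $\tau\in\D$. Unless stated otherwise, the environment is from now on a fixed element of $\Xi_0$.

\subsection{A Zvonkin-type transformation}

\begin{lemma}\label{lem:short}
Let $\tau\in\D$. As $v\downarrow0$, uniformly in $t$ and locally uniformly in $x$,
\[
\int\Pi(t,x;t+v,y)(y-x)^2\,dy=v+o(v),\qquad\int\Pi(t,x;t+v,y)(y-x)^4\,dy=O(v^2),
\]
and $g_{t+v}(x)-g_t(x)=o(\sqrt v)$ for $t+v\le\tau$.
\end{lemma}

\begin{proof}
It suffices to argue along sequences on which $(t,x)$ converges. Substitute $y=x+\sqrt v\,w$ in \eqref{eq:Pi}. Then $\Lambda\to1$, and $\Lambda\le Ce^{c|w|}$ by \eqref{eq:growth}. The first two statements follow by dominated convergence. By \eqref{eq:g_mean} and the Chapman--Kolmogorov equation,
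\[
\frac{g_t(x)-g_{t+v}(x)}{\sqrt v}=\int K_1(w)\,\Lambda\,\frac{g_{t+v}(x+\sqrt v\,w)-g_{t+v}(x)}{\sqrt v}\,dw .
\]
The integrand is bounded by $CK_1(w)|w|e^{c|w|}$. For $\sqrt v|w|\le1$ this follows from the local boundedness of $J$, and otherwise from \eqref{eq:growth} and $Zg=V$. The integrand converges to a constant multiple of $wK_1(w)$, whose integral is zero.
\end{proof}

\begin{proposition}\label{prop:zvonkin}
For every $(s,x)$, the SDE \eqref{eq:sde} has a solution on some stochastic basis, with $W$ adapted to the augmented filtration of $X$. For every solution and every $\tau\in\D$ with $\tau>s$,
\begin{equation}\label{eq:zvonkin}
g_t(X_t)=\E[X_\tau\mid\F_t]=g_s(x)+\int_s^tJ_u(X_u)\,dW_u,\qquad t\in[s,\tau].
\end{equation}
\end{proposition}

\begin{proof}
Let $X$ be a continuous process which satisfies Definition~\ref{def:solution}(i). By Lemma~\ref{lem:short}, the sums $\sum_{t_i<t}\one_{\{|X_{t_i}|\le R\}}\bigl((\di X)^2-(t_{i+1}-t_i)\bigr)$ tend to zero in $L^2(\P)$. Hence
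\begin{equation}\label{eq:qvX}
\sum_{t_i<t}(\di X)^2\to t-s\qquad\text{in probability.}
\end{equation}
By \eqref{eq:g_mean}, $Y^\tau_t=g^\tau_t(X_t)=\E[X_\tau\mid\F_t]$ is a continuous martingale. The last statement of Lemma~\ref{lem:short}, the continuity of $J$ and \eqref{eq:qvX} give, on $[s,\tau]$,
\begin{equation}\label{eq:dY}
\di Y^\tau\approx J^\tau_{t_i}(X_{t_i})\,\di X .
\end{equation}
We use two standard facts about a continuous local martingale $N$. First, $\di\int f\,dN\approx f_{t_i}\di N$ for every continuous adapted $f$. Second, $N$ is constant if $\di N\approx0$. If $X$ is a solution, then \eqref{eq:dY} and the first fact give $\di\bigl(Y^\tau-\int J(X)\,dW\bigr)\approx0$. The second fact then proves \eqref{eq:zvonkin}.

For existence, let $X$ be the Markov process with transition density $\Pi$, started from $(s,x)$. Theorem~\ref{thm:green} and \eqref{eq:growth} give $\E|X_{t'}-X_t|^4\le C|t'-t|^2$, so $X$ can be taken continuous. We equip it with its augmented filtration. Let $R>|x|$, and let $\theta_R$ be the exit time of $X$ from $(-R,R)$. By Theorem~\ref{thm:pde}(ii), there is $n$ such that
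\begin{equation}\label{eq:near}
|J^\tau-1|\le\tfrac12\quad\text{on }I_{n,\tau}\times[-R-1,R+1],\qquad\text{for all }\tau\in\D_n .
\end{equation}
Define
\[
W^R_t=\sum_{\tau\in\D_n,\ \tau>s}\ \int_{I_{n,\tau}\cap[s,t\wedge\theta_R]}\frac{dY^\tau_u}{J^\tau_u(X_u)} .
\]
By \eqref{eq:dY}, we have $\di W^R\approx\di X_{\cdot\wedge\theta_R}$. The second fact shows that the processes $W^R$ are consistent as $R$ varies. They define a continuous local martingale $W$ with $\di W\approx\di X$, which is a Brownian motion by \eqref{eq:qvX} and L\'evy's theorem.
\end{proof}

\subsection{Proof of Theorem \ref{thm:strong}}\label{sec:proof_strong}

Strong existence, uniqueness and convergence all follow from one stability statement.

\begin{proposition}\label{prop:stability}
Let $(\eps_k)$ be any sequence for which \eqref{eq:as} holds in the given environment. Let $X$ be a solution of \eqref{eq:sde}, and let $s'\in[s,T)$. Let $X^k$ solve the SDE with drift $b^{\eps_k}$ and the same Brownian motion, with $X^k_{s'}=X_{s'}$. Then $\sup_{[s',T]}|X^k-X|\to0$ in $\P$-probability.
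\end{proposition}

\begin{proof}
Fix $R>|x|$, choose $n$ as in \eqref{eq:near}, and let $m_t=m^\tau_t$ for $t\in I_{n,\tau}$. Since $\Lambda$ is locally bounded and $K\in L^2((0,T)\times\R)$, Theorem~\ref{thm:pde}(iii) gives
\[
\E\int_s^Tm_t(X_t)^2\one_{\{|X_t|\le R\}}\,dt\le C\int_s^T\!\!\int_{-R}^RK_{t-s}(y-x)\,m_t(y)^2\,dy\,dt<\infty .
\]
Let $\theta$ be the first time $t\ge s'$ at which $|X_t|\ge R$, or $\int_{s'}^tm_u(X_u)^2\,du\ge B$, or $t=T$. Then $\P(\theta<T)$ is small if we choose first $R$ and then $B$ large. Let $\theta_k$ be the minimum of $\theta$ and the first time at which $|X^k-X|=1$. Put
\[
e_k(t)=\sup_\sigma\E\bigl|X^k_{\sigma\wedge\theta_k}-X_{\sigma\wedge\theta_k}\bigr|,
\]
where $\sigma$ ranges over stopping times with values in $[s',t]$. Taking for $\sigma$ a hitting time gives $\P(\sup_{[s',\theta]}|X^k-X|\ge\beta)\le e_k(T)/\beta$ for $\beta\in(0,1]$. So it suffices to prove that $e_k(T)\to0$.

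We argue by induction over the intervals $[t_0,\tau]=I_{n,\tau}\cap[s',T]$. Assume that $e_k(t_0)\to0$. Let $\gamma_k$ be the supremum of $|g^{\eps_k}-g|+|\partial_xg^{\eps_k}-J|$ over $[t_0,\tau]\times[-R-1,R+1]$, so that $\gamma_k\to0$. We work on the event $\{\theta_k>t_0\}$ and up to time $\tau\wedge\theta_k$. By \eqref{eq:near}, the process $U_t=g^{\eps_k}_t(X^k_t)-g_t(X_t)$ satisfies
\begin{equation}\label{eq:U}
|U|\le2|X^k-X|+\gamma_k,\qquad|X^k-X|\le2|U|+2\gamma_k .
\end{equation}
It\^o's formula for $g^{\eps_k}$ and \eqref{eq:zvonkin} give $dU=(\partial_xg^{\eps_k}(X^k)-J(X))\,dW$. Hence, by Theorem~\ref{thm:pde}(iii) and the subadditivity of $\omega$,
\[
\frac{d\langle U\rangle_t}{dt}\le2\gamma_k^2+4m_t(X_t)^2\bigl(\omega(|U_t|)+\omega(\gamma_k)\bigr).
\]
Since $1/\omega$ is not integrable at zero, there is for each $j\ge1$ a continuous function $\psi_j$, compactly supported in $(0,1/j)$, with $0\le\psi_j\le1/(j\omega)$ and $\int\psi_j=1$. Define $\phi_j$ by $\phi_j''(r)=\psi_j(|r|)$ and $\phi_j(0)=\phi_j'(0)=0$. Then $|r|-1/j\le\phi_j(r)\le|r|$. It\^o's formula for $\phi_j(U)$ and \eqref{eq:U} yield
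\[
e_k(\tau)\lesssim e_k(t_0)+\gamma_k+\frac{1+B}j+\bigl(T\gamma_k^2+B\,\omega(\gamma_k)\bigr)\sup\psi_j .
\]
Let $k\to\infty$ and then $j\to\infty$ to obtain $e_k(\tau)\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:strong}]
By Proposition~\ref{prop:stability} with $s'=s$, every solution is the limit in probability of $X^{\eps_k}$. For a fixed environment, these processes are adapted functionals of $W-W_s$. So solutions are pathwise unique, and adapted to the augmented filtration of $W-W_s$.

Proposition~\ref{prop:zvonkin} provides a solution on one stochastic basis. Whether $(X^{\eps_k})$ is Cauchy in probability depends only on the law of $W$. The sequence therefore converges on every basis, and the limit $(X,W-W_s)$ always has the same law. Hence $X$ and $W-W_s$ generate the same augmented filtration, and Definition~\ref{def:solution} holds for this filtration. It also holds for $(\F_t)_t$, because the increments of $W$ after time $t$ are independent of $\F_t$. This proves (i).

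By dominated convergence, $(X^{\eps_k})$ is Cauchy in $\bP\otimes\P$-probability, so $X$ has a jointly measurable version. Every sequence $\eps\to0$ has a subsequence which satisfies \eqref{eq:as} $\bP$-a.s. Along this subsequence, $X^\eps\to X$ by Proposition~\ref{prop:stability}. This proves (ii).
\end{proof}

\section{The coalescing flow}\label{sec:coalescence}

\subsection{The two-point motion}

Let $x<x'$, and write $X=X^{s,x}$ and $X'=X^{s,x'}$. Solutions of \eqref{eq:sde_eps} do not cross, so $X\le X'$ a.s. In particular $g_t$ is nondecreasing, by \eqref{eq:g_mean}. By \eqref{eq:zvonkin},
\begin{equation}\label{eq:Delta}
\Delta_t=g_t(X'_t)-g_t(X_t)=\E[X'_\tau-X_\tau\mid\F_t]
\end{equation}
is a nonnegative martingale for each $\tau\in\D$ with $\tau>s$. Optional stopping shows that if $X$ and $X'$ meet, then they agree at all later times in $\D$, and hence at all later times. We have
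\[
d\langle\Delta\rangle_t=2\Delta_t\Gamma_t\,dt,\qquad\text{where}\quad
\Gamma_t=\frac{(J_t(X'_t)-J_t(X_t))^2}{2\Delta_t}\,\one_{\{\Delta_t>0\}} .
\]
Our aim is to show that time averages of $\Gamma$ are close to $1$.

Fix $s<T$, $R>0$ and $\eta\in(0,1/10]$, and let $x,x'\in[-R,R]$. By Theorem~\ref{thm:pde}(ii), we can fix $\tau\in\D$ with $\tau>s$ such that
\[
|J-1|\le\eta\qquad\text{on }[s,\tau]\times[-R-3,R+3].
\]
In the rest of this section, $C$ denotes an absolute constant. Constants $C'$, smallness thresholds and $o(1)$ terms may depend on the environment, $s$, $R$, $\eta$ and $\tau$, but not on $x$ and $x'$.

If $|X_t|\le R+2$ and $\Delta_t\le1/2$, then $X'_t\le X_t+1$ because $g_t$ is nondecreasing. Using Theorem~\ref{thm:pde}(i) with exponent $0.49$, we then have
\begin{equation}\label{eq:crude}
|\Delta_t-(X'_t-X_t)|\le\eta\,(X'_t-X_t),\qquad\Gamma_t\le C'\Delta_t^{-0.02}.
\end{equation}

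\begin{lemma}\label{lem:block}
Let $\ell>0$ be sufficiently small, put $\delta=\ell^{3/2}$, and let $t$ be a stopping time. Let $\mathcal G$ be the event that
\[
|X_u-X_t|<\ell^{2/3}\quad\text{and}\quad|\Delta_u-\Delta_t|<\ell^{9/8}\qquad\text{for all }u\in[t,t+\delta].
\]
On the event $\{t\le(s+\tau)/2,\ |X_t|\le R+1,\ \ell/2\le\Delta_t\le2\ell\}$, we have
\[
\P(\mathcal G^c\mid\F_t)\le\ell,\qquad
\Bigl|\E\Bigl[\one_{\mathcal G}\,\frac1\delta\int_t^{t+\delta}\Gamma_u\,du\Bigm|\F_t\Bigr]-1\Bigr|\le5\eta .
\]
\end{lemma}

\begin{proof}
Consider the time interval from $t$ until one of the two inequalities fails, or until $t+\delta$. On it, the brackets of the martingales $g(X)$ and $\Delta$ grow by at most $2\ell^{3/2}$ and $C'\ell^{2.48}$ respectively. If $X$ moves by $\ell^{2/3}$, then $g(X)$ moves by at least $\ell^{2/3}/2$, by Lemma~\ref{lem:short}. The exponential martingale inequality now gives the first bound.

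Put $r=X'_t-X_t$, which lies in $[\ell/4,4\ell]$. The ratio $\Delta_u/(X'_u-X_u)$ is the mean of $J_u$ over $[X_u,X'_u]$. On $\mathcal G$, it changes by at most $C'\ell^{0.49\cdot2/3}$ during $[t,t+\delta]$. It follows that $|X'_u-X_u-r|\le C'\ell^{9/8}$, and therefore
\[
\bigl|(J_u(X'_u)-J_u(X_u))^2-(J_u(X_u+r)-J_u(X_u))^2\bigr|\le C'\ell^{0.49(1+9/8)}=o(\ell).
\]
Since $\Theta^r\le C'\ell^{-0.02}$ on $[s,\tau]\times[-R-2,R+2]$, we obtain
\begin{equation}\label{eq:freeze}
\Gamma_u=\frac r{\Delta_t}\,\Theta^r_u(X_u)+o(1)\qquad\text{on }\mathcal G,\quad\text{as }\ell\to0 .
\end{equation}

In the conditional expectation of $\one_{\mathcal G}\Theta^r_u(X_u)$ we may replace $\mathcal G$ by $\{|X_u-X_t|<\ell^{2/3}\}$, at a cost of $C'\ell^{0.98}$. The variable $r$ is $\F_t$-measurable. So by the strong Markov property and \eqref{eq:Pi}, the time average of this conditional expectation is
\begin{equation}\label{eq:average}
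\frac{1+o(1)}\delta\int_0^\delta\!\!\int_{|w|<\ell^{2/3}}K_v(w)\,\Theta^r_{t+v}(X_t+w)\,dw\,dv+o(1).
\end{equation}
The function $K_v(w)\one_{\{|w|<\ell^{2/3}\}}$ is even and nonincreasing in $|w|$. It is therefore a mixture of uniform densities on centered intervals, of total weight $1-o(1)$. The intervals shorter than $r^{7/8}$ have weight at most $r^{7/8}K_v(0)$. The average of this weight over $v\in(0,\delta)$ is $O(\ell^{1/8})$, so they contribute $o(1)$ to \eqref{eq:average}. Proposition~\ref{prop:qv} applies to the other intervals. Hence \eqref{eq:average} lies within $o(1)$ of $[(1-\eta)^2,(1+\eta)^2]$. Since $\Delta_t/r\in[1-\eta,1+\eta]$, the second bound follows from \eqref{eq:freeze}.
\end{proof}

For $0<v\le L$, let $\theta=\theta_{L,v}$ be the first time $t\ge s$ at which $\Delta_t\notin(0,L)$, or $|X_t|=R+1$, or $t=s+v$. Put $A_t=\int_s^t\Gamma_u\,du$.

\begin{proposition}\label{prop:clock}
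If $L$ is sufficiently small, then $\E|A_\theta-(\theta-s)|^2\le C\eta^2L\,\Delta_s$.
\end{proposition}

\begin{proof}
Choose a Lipschitz function $\chi$ with values in $[0,1]$ and support in $[1/2,2]$, such that $\sum_{\ell\in2^{\mathbb Z}}\chi(r/\ell)=1$ for $r>0$. Then
\[
A_\theta-(\theta-s)=\sum_{\ell\in2^{\mathbb Z},\ \ell\le2L}S_\ell,\qquad S_\ell=\int_s^\theta\chi(\Delta_u/\ell)(\Gamma_u-1)\,du .
\]
By Minkowski's inequality, it suffices to show that $\E S_\ell^2\le C\eta^2\ell\Delta_s$.

Fix $\ell$ and put $\delta=\ell^{3/2}$. Let $\sigma_0$ be the first time from $s$ on at which $\Delta\in[\ell/2,2\ell]$, and let $\sigma_{i+1}$ be the first such time from $\sigma_i+\delta$ on. Let $N$ be the number of indices $i$ with $\sigma_i<\theta$. The blocks $[\sigma_i,\sigma_i+\delta)$, $i<N$, are disjoint, and they cover all times which contribute to $S_\ell$. Lemma~\ref{lem:block} applies to each of them.

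\begin{claim}
We have $\E[\delta N]\le C\Delta_s$ and $\E[(\delta N)^2]\le C\ell\Delta_s$.
\end{claim}

It\^o's formula for the concave function $\ell(1-e^{-r/\ell})$ gives, for every stopping time $\sigma$ with values in $[s,\tau]$,
\[
\E\Bigl[\int_\sigma^\tau\one_{\{\ell/4\le\Delta_u\le4\ell\}}\Gamma_u\,du\Bigm|\F_\sigma\Bigr]\le C(\ell\wedge\Delta_\sigma).
\]
By Lemma~\ref{lem:block}, each block contributes at least $\delta/2$ to this integral in conditional expectation. Taking $\sigma=s$ proves the first bound. Taking $\sigma=\sigma_i\wedge\tau$ gives $\delta\,\E[N-i\mid\F_{\sigma_i}]\le C\ell$ on $\{i<N\}$. Since $N^2\le2\sum_{i<N}(N-i)$, the second bound follows.

Now set
\[
\beta_i=\one_{\{i<N\}}\int_{\sigma_i}^{\sigma_i+\delta}\chi(\Delta_u/\ell)(\Gamma_u-1)\one_{\{|X_u|\le R+2\}}\,du .
\]
By \eqref{eq:crude}, $|\beta_i|\le C'\ell^{-0.02}\delta$. Only the last block can extend beyond $\theta$, so
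\[
\Bigl|S_\ell-\sum_i\beta_i\Bigr|\le C'\ell^{-0.02}\delta\,\one_{\{N\ge1\}} .
\]
On the event $\mathcal G$ of a block, $\chi(\Delta_u/\ell)$ varies by $O(\ell^{1/8})$. Hence Lemma~\ref{lem:block} gives $|\E[\beta_i\mid\F_{\sigma_i}]|\le6\eta\delta\one_{\{i<N\}}$ for small $\ell$. The variables $\beta_i-\E[\beta_i\mid\F_{\sigma_i}]$ are martingale differences. Using the claim, we conclude that
\begin{align*}
(\E S_\ell^2)^{1/2}&\le6\eta\,\bigl(\E[(\delta N)^2]\bigr)^{1/2}+C'\ell^{-0.02}\delta\,(\E N)^{1/2}\\
&\le\bigl(C\eta+C'\ell^{0.23}\bigr)(\ell\Delta_s)^{1/2}.
\end{align*}
For small $L$ we have $C'\ell^{0.23}\le\eta$, which completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:flow}}

\begin{proof}[Proof of (i)]
Define $X_{s,t}(x)$ as the infimum of $X^{s,x'}_t$ over rational $x'>x$. This function is nondecreasing and right-continuous. It is a modification, because solutions are ordered and $\E X^{s,x}_t=\int\Pi(s,x;t,y)\,y\,dy$ is continuous in $x$.

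By Proposition~\ref{prop:stability}, $X^{\eps_k}_{s',t}(X_{s,s'}(x))\to X_{s,t}(x)$ in probability. The variable $X_{s,s'}(x)$ is independent of the increments of $W$ after $s'$. Conditioning on it shows that the same sequence converges to $X_{s',t}(X_{s,s'}(x))$.
\end{proof}

\begin{proof}[Proof of (ii)]
Put $\lambda=\sqrt\eta$, $L=v/\lambda$ and $\theta=\theta_{L,v}$, with $v$ small. For $a>0$, It\^o's formula shows that $\exp(-\Delta_t/(a-A_t))$ is a bounded martingale when stopped at $\theta$ or when $A$ reaches a level $a'<a$. Let $a'\uparrow a$. The stopped value tends to $1$ on $\{\Delta_\theta=0,\,A_\theta<a\}$, and to $0$ on $\{A_\theta>a\}$. Hence
\[
\P(\Delta_\theta=0,\ A_\theta<a)\le e^{-\Delta_s/a},\qquad\P(A_\theta>a)\le1-e^{-\Delta_s/a}.
\]
By Proposition~\ref{prop:clock}, we have $\P(|A_\theta-(\theta-s)|\ge\lambda v)\le C\lambda\Delta_s/v$. Taking $a=(1\pm\lambda)v$, and using optional stopping for the last bound, we get
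\begin{equation}\label{eq:three}
\begin{aligned}
\P(\Delta_\theta=0)&\le e^{-\Delta_s/v}+C\lambda\Delta_s/v,\\
\P(\theta=s+v)&\le1-e^{-\Delta_s/v}+C\lambda\Delta_s/v,\\
\P(\Delta_\theta\ge L)&\le\lambda\Delta_s/v .
\end{aligned}
\end{equation}

It remains to bound the probability that $|X_\theta|=R+1$. Let $\zeta$ be the first time at which $\Delta=0$ or $|X|=R+1$. By \eqref{eq:three}, $\P(\zeta>s+v)\le C\Delta_s/v$ for all small $v$. Put $Y=g(X)$ and $v_k=2^{-k}v$. If $|X_\theta|=R+1$ and $v$ is small, then $\zeta=\theta\le s+v$ and $|Y_\zeta-Y_s|\ge1/2>\sum_{k\ge0}v_k^{1/4}$. So for some $k\ge0$,
\[
\bigl|Y_{\zeta\wedge(s+v_k)}-Y_{\zeta\wedge(s+v_{k+1})}\bigr|>v_k^{1/4}.
\]
This increment vanishes unless $\zeta>s+v_{k+1}$. By \eqref{eq:zvonkin} and the BDG inequality, its eighth moment given $\F_{s+v_{k+1}}$ is at most $Cv_k^4$. Therefore
\begin{equation}\label{eq:exit}
\P(|X_\theta|=R+1)\le C\sum_{k\ge0}v_k^2\,\frac{\Delta_s}{v_k}\le Cv\Delta_s .
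\end{equation}

Outside the events $\{\Delta_\theta\ge L\}$ and $\{|X_\theta|=R+1\}$, the equality $X_{s+v}=X'_{s+v}$ implies $\Delta_\theta=0$, and its failure implies $\theta=s+v$. Combining \eqref{eq:three} and \eqref{eq:exit} with $|\Delta_s-(x'-x)|\le\eta(x'-x)$, we obtain
\[
\bigl|\P(X_{s+v}=X'_{s+v})-e^{-(x'-x)/v}\bigr|\le C\bigl(\sqrt\eta+v^2\bigr)\frac{x'-x}v
\]
for all small $v$, uniformly in $x$ and $x'$. Since $C$ is absolute and $\eta$ is arbitrary, \eqref{eq:rate} follows.
\end{proof}

\begin{proof}[Proof of (iii)]
Divide $(x,x']$ into $2^n$ equal half-open intervals. Let $\mathcal N^n_{s,t}$ be the number of those at whose endpoints $X_{s,t}$ takes different values. This number is nondecreasing in $n$. If it stays bounded, then the Stieltjes measure of $X_{s,t}$ on $(x,x']$ consists of exactly $\lim_n\mathcal N^n_{s,t}$ atoms. Summing \eqref{eq:rate} over the intervals and using monotone convergence gives
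\[
\E\Bigl[\lim_n\mathcal N^n_{s,s+v}\Bigr]=(1+o(1))\,\frac{x'-x}v\qquad\text{as }v\downarrow0 .
\]
Solutions which have met stay together, so $\mathcal N^n_{s,t}\le\mathcal N^n_{s,s+v}$ a.s.\ for $t\ge s+v$. This proves (iii) for every $t>s$.
\end{proof}

\section{Application to linear SPDEs}\label{sec:spde}

\begin{proof}[Proof of Corollary \ref{cor:spde}]
Let $\vartheta$ belong to $C_c(\R)$ or be the indicator of $(-\infty,y]$, and set $\vartheta(+\infty)=0$. For each $x$, Theorem~\ref{thm:strong}(ii) gives $X^\eps_{0,t}(x)\to X_{0,t}(x)$ in $\bP\otimes\P$-probability. The limit has a density, so $\vartheta(X^\eps_{0,t}(x))\to\vartheta(X_{0,t}(x))$ in $L^1(\bP\otimes\P)$. Integration against $|\mu_\initial|$ and dominated convergence prove both limits. By Theorem~\ref{thm:flow}(iii), the map $X_{0,t}$ a.s.\ takes finitely many values on the support of $\mu_\initial$. Hence $\mu_t$ is a finite sum of atoms, and $u_t$ is a step function.
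\end{proof}

\end{document}
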